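\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[Non-smoothability with rational coefficients]
{Non-smoothability of algebraic cycles\\ with rational coefficients}
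\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The smoothing problem of Borel and Haefliger, with rational coefficients,
asks whether every algebraic cohomology class on a complex projective
manifold is a rational linear combination of classes of smooth subvarieties.
The answer is shown to be negative. It is already negative in dimension~$6$,
which is the least possible dimension by a theorem of Kleiman.

The problem is then studied on Grassmannians. Every smooth subvariety of
codimension~$2$ in~$\Gr(3,6)$ has class proportional to the square of the
hyperplane class. The analogous statement holds in codimension~$c$
in~$\Gr(m,n)$ when $c<m\le n/2$ and $n\ge 8c^6$. For all~$m$, the span of the
classes of smooth subvarieties of codimension~$c$ is determined once~$n$ is
large in terms of~$c$.

The obstructions come from trace identities for curvature, read in the
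cohomology of tensor powers of the cotangent bundle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{An overview}

\subsubsection{The problem}
Borel and Haefliger~\cite{BH} asked in 1961 whether the class of a subvariety
of a complex projective manifold is always an integral combination of classes
of smooth subvarieties. Hartshorne, Rees, and Thomas~\cite{HRT} found that the
Schubert class~$\sigma_2$ on~$\Gr(3,6)$ is not. Their example is the point of
departure of Bryant's study of extremal cycles~\cite{Br}. Bryant proves, among
much else, that no positive multiple of~$\sigma_2$ is the class of a smooth
subvariety.

Bryant's method rests on positivity, and so it applies on the boundary of the
effective cone. It does not exclude that a multiple of~$\sigma_2$ is the
difference of two smooth classes from the interior of the cone. This is a
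special case of the rational form of the problem:
\begin{quote}
\emph{Is every algebraic class on a complex projective manifold a rational
linear combination of classes of smooth subvarieties?}
\end{quote}

Kleiman~\cite[Theorem~5.8]{Kl} proved in 1969 that the answer is yes in
codimension~$c$ on manifolds of dimension at most~$2c+1$. Koll\'ar and
Voisin~\cite{KV} obtained the integral statement for cycles below the middle
dimension, and they describe the rational problem outside Kleiman's range as
completely open. The integral counterexamples, such as those
of~\cite{HRT,BD}, depend on divisibility and give no information about it.

Benoist and Voisin~\cite{BV} showed that Hartshorne's conjecture on complete
intersections would imply a negative answer on large Grassmannians. They also
showed that symplectic submanifolds always span the rational cohomology in
even degrees, so that one should not expect a topological obstruction. They
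single out~$\Gr(3,6)$ as a case in which the answer was unknown.

\subsubsection{The results}
In this article, I show that the answer is no.

The smallest example is the product of an abelian surface~$A$ with its
generalized Kummer fourfold~$Y$. The class of the universal subscheme
of~$A\times Y$ is not a rational combination of classes of smooth subvarieties,
or even of local complete intersections (Theorem~\ref{thm:six}). By Kleiman's
theorem, no example has dimension less than~$6$.

On Grassmannians, much more can be said. Let~$h$ be the hyperplane class
of~$\Gr(m,n)$, and assume, as one may by duality, that~$m\le n/2$.
\begin{enumerate}
\item If $m\ge3$, every smooth subvariety of codimension~$2$ has class
proportional to~$h^2$ (Theorem~\ref{thm:two}). This settles the case
of~$\Gr(3,6)$.
\item If $m>c$ and $n\ge8c^6$, every smooth subvariety of codimension~$c$ has
class proportional to~$h^c$ (Theorem~\ref{thm:small}). The answer is therefore
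no in every codimension~$c\ge2$. The condition~$m>c$ is sharp.
\item For arbitrary~$m$, and $n$ large in terms of~$c$, the smooth subvarieties
of codimension~$c$ span the same space as the top Chern classes of the bundles
of rank~$c$ that are associated to the tautological subbundle
(Theorem~\ref{thm:span}).
\end{enumerate}
The last statement follows from Theorem~\ref{thm:bundles}, which describes the
Chern classes of all bundles of small rank on subvarieties of small
codimension. None of these results has a hypothesis on degrees.

\subsubsection{The source of the obstruction}
The curvature of a holomorphic bundle~$E$ is a matrix of $(1,1)$-forms. To get
a de~Rham class from it, one takes exterior products of all the $1$-forms
involved. To get a Dolbeault class, one need only do this with the
$(0,1)$-forms. The $(1,0)$-forms can be kept apart, as factors in a tensor
power of the cotangent bundle.

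This reveals new consequences of a bound on the rank. For example, if~$E$ has
rank~$r$, contract its second Chern form with two vectors of type~$(1,0)$. The
result is a $2$-form built from at most~$r^2$ pairs of $1$-forms, so its
$(r^2{+}1)$-st power is zero. This is a polynomial equation on the
class~$c_2(E)$, with values in the cohomology of a tensor bundle. On a
Hermitian symmetric space, invariant forms with values in tensor bundles are
harmonic. The equation must then hold pointwise for the invariant
representative of~$c_2(E)$, and it can be studied by linear algebra.

A smooth subvariety need not be the zero locus of a section of a bundle, so
more is required to treat cycles. In codimension~$2$, I use a trace identity
for the ideal sheaf (Proposition~\ref{prop:cubic}). In higher codimension, I
use the identities for the normal bundle, and show that they lift to the
ambient space after being raised to a bounded power
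(Proposition~\ref{prop:restrict}).

\subsubsection{Earlier uses of these ideas}
The tensor-valued traces of curvature are the `big Chern classes' of
Kapranov~\cite{Ka}. Ramadoss showed that they are determined by the Chern
character~\cite{Ra1}. He also used them to restrict the Chern classes of
bundles on Grassmannians and to rule out certain morphisms between
Grassmannians~\cite{Ra2}. That article is the closest precedent for the method
used here. In particular, I believe that it contains the substance of
Proposition~\ref{prop:rank2} below, on bundles of rank~$2$, and I claim no
novelty for that proposition. Combined with the Barth--Lefschetz theorem and
Serre's construction, as in~\cite{BV}, it already gives
Theorem~\ref{thm:two} for~$n\ge7$. This connection with the smoothing problem
seems not to have been noticed.

The passage between trace identities and representations of symmetric groups
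is classical~\cite{Pr,BR}. The use of Hodge index inequalities to find the
Picard group in~\S\ref{ssec:G36} is in the spirit of Arrondo's work on
Grassmannians of lines~\cite{Ar1}.

\subsection{Background}\label{ssec:background}

\begin{definition}[Rational smoothability]
A class in~$H^{2c}(X,\bbQ)$, where $X$ is a projective manifold, is
\emph{rationally smoothable} if it lies in the $\bbQ$-span of the classes of
the smooth closed subvarieties of codimension~$c$.
\end{definition}

A cycle whose class is not rationally smoothable is, a fortiori, not a
combination of smooth subvarieties in the rational Chow group.

The following four results will be quoted. None is needed for
Theorems~\ref{thm:six} and~\ref{thm:small}.

\subsubsection{The Barth--Lefschetz theorem}\label{sssec:BL}
If $Z\subset M=\Gr(m,n)$ is a connected smooth subvariety of codimension~$c$,
then $\pi_j(M,Z)=0$ for $j\le n-2c$. This is due to Sommese~\cite{So}; see
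also~\cite{KW}. Thus restriction in integral cohomology is bijective in degrees
less than~$n-2c$. In degree~$n-2c$, it is injective with torsion-free cokernel.

\subsubsection{Serre's construction}\label{sssec:Serre}
Let $Z$ be smooth of codimension~$2$ in a projective manifold~$X$, with normal
bundle~$N$. If $\det N$ extends to a line bundle~$L$ on~$X$ with
$H^2(X,L^{-1})=0$, then $Z$ is the zero scheme of a section of a bundle~$E$ of
rank~$2$, and so~$[Z]=c_2(E)$. See~\cite{Ar2}.

\subsubsection{The Hodge index theorem for Schur classes}\label{sssec:HR}
Let $E$ be a globally generated bundle on a connected projective manifold~$Z$,
and let $\lambda$ be a partition of~$\dim Z-2$. Then the quadratic form
$D\mapsto\int_ZD^2s_\lambda(E)$ on~$H^{1,1}(Z,\bbR)$ has at most one positive
eigenvalue. Here $s_\lambda=\det(c_{\lambda_i+j-i})$. Ross and Toma~\cite{RT}
prove this for ample~$E$. For globally generated~$E$, pull back to a smooth
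finite cover on which a fixed ample line bundle has a $p$-th root~\cite{BG},
twist by that root, and let $p$ tend to infinity.

\subsubsection{Invariants of matrices}\label{sssec:Procesi}
The algebra of polynomials on~$(\gl_r)^k$ that are invariant under simultaneous
conjugation is generated by the traces of finitely many words in the $k$
matrices~\cite{Pr}.

\subsection{Notation}
All varieties are complex, and subvarieties are closed and irreducible. The
holomorphic cotangent bundle is~$\Omega$. On a compact K\"ahler manifold,
$H^{p,q}$ is identified with~$H^q(\Omega^p)$. An \emph{invariant polynomial}
on~$(\gl_r)^k$ is one that is invariant under simultaneous conjugation.

The Grassmannian of $m$-planes in~$\bbC^n$ is~$\Gr(m,n)$, and~$l=n-m$. Its
tautological subbundle and quotient bundle are $S$ and~$Q$. The Schubert
classes are $\sigma_\lambda=s_\lambda(Q)$, and~$h=\sigma_1$. The Schur functor
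of a partition~$\lambda$ is~$\mathbb S_\lambda$, and $\rho_\lambda$ is the
corresponding representation of the Lie algebra~$\gl_m$. The inclusion of a
subvariety is denoted by~$\iota$.

\section{Curvature and Tensor-Valued Cohomology}

In this section, $X$ is a compact K\"ahler manifold. Each holomorphic
bundle~$E$ is given a Hermitian metric, and $\Theta_E$ is the curvature of its
Chern connection, scaled so that $\det(1+\Theta_E)$ represents~$c(E)$. In a
holomorphic frame, its entries are $\dbar$-closed $(1,1)$-forms.

\subsection{Trace forms}
For a vector~$u$ of type~$(1,0)$, let $\Theta_E(u)$ be the contraction
of~$\Theta_E$ with~$u$. It is a matrix of $(0,1)$-forms. The formula
\[
\tau_q(E)(u_1,\dots,u_q)=\tr\bigl(\Theta_E(u_1)\cdots\Theta_E(u_q)\bigr)
\]
defines a $\dbar$-closed $(0,q)$-form~$\tau_q(E)$ with values
in~$\Omega^{\ot q}$. Its skew-symmetrization in the~$u_i$ represents a nonzero
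universal multiple of~$\ch_q(E)$.

The next fact is contained in~\cite[Theorem~5]{Ra1}. The proof is short, so I
include it.

\begin{proposition}\label{prop:ch}
Let $E_a$ be holomorphic bundles on~$X$, and let $n_a$ be rational numbers such
that $\sum n_a\ch(E_a)=0$ in~$H^*(X,\bbQ)$. Then $\sum n_a\tau_q(E_a)$ is
$\dbar$-exact for every~$q\ge1$.
\end{proposition}

\begin{proof}
If $\gamma$ is a $\dbar$-closed form with values in a Hermitian holomorphic
bundle~$W$, then $\Theta_W\wedge\gamma$ is a constant multiple
of~$\dbar\nabla^{1,0}\gamma$. Apply this to $\gamma=\Theta_E$, regarded as a
$(0,1)$-form with values in~$W=\Omega\ot\End E$. It follows that
\[
(u,v)\longmapsto\Theta_E(u)\Theta_E(v)+\Theta_E(v)\Theta_E(u)
\]
is $\dbar$-cohomologous to the form obtained, up to sign, by letting
$\Theta_\Omega$ act on the cotangent factor of~$\Theta_E$. Multiply by further
factors~$\Theta_E(u_i)$ and take the trace. The result is that the
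symmetrization of~$[\tau_q(E)]$ in two adjacent arguments is the image
of~$[\tau_{q-1}(E)]$ under a linear map that does not depend on~$E$.

Set $t_q=\sum n_a[\tau_q(E_a)]$. By hypothesis, $t_1=0$. If $t_{q-1}=0$, then
$t_q$ is skew-symmetric. It is therefore a multiple of~$\sum n_a\ch_q(E_a)$,
which is zero.
\end{proof}

\subsection{Several copies of the cotangent bundle}\label{ssec:copies}
Fix $k\ge1$, and let $B_X=\Lambda(\Omega^{\oplus k})$. Forms of type~$(0,*)$
with values in~$B_X$ are the sections of the exterior algebra
of~$\Omega^{\oplus k}\oplus\overline\Omega$, and $\dbar$ is a derivation of
this algebra. The ring
\[
R_k(X)=\bigoplus_q H^q\bigl(X,\Lambda^q(\Omega^{\oplus k})\bigr)
\]
is commutative, and it is contravariant in~$X$. For $k=1$, it is the sum of the
groups~$H^{q,q}(X)$.

Let $\Theta_{E,i}$ be the copy of~$\Theta_E$ whose cotangent factor is placed
in the $i$-th summand of~$\Omega^{\oplus k}$. The entries of all these matrices
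commute. If $E$ has rank~$r$ and $f$ is an invariant polynomial on~$(\gl_r)^k$,
then $f(\Theta_{E,1},\dots,\Theta_{E,k})$ is a global $\dbar$-closed form.
Denote its class by
\[
f[E]\in R_k(X).
\]
For $k=1$, this is the usual characteristic class.

If $w$ is a word of length~$q$ in $k$ letters, then $(\tr w)[E]$ is the image
of~$[\tau_q(E)]$ under a bundle map
$\Omega^{\ot q}\to\Lambda^q(\Omega^{\oplus k})$ that depends only on~$w$.
Consequently, under the hypothesis of Proposition~\ref{prop:ch},
\begin{equation}\label{eq:words}
\sum n_a\,(\tr w)[E_a]=0.
\end{equation}

A second construction counts the variables on which a polynomial depends. For
a homogeneous invariant polynomial~$P$ of degree~$j\ge1$ on~$\gl_r$, set
\[
D_kP(X_1,\dots,X_{2k})=\det\bigl(dP_{X_{k+b}}(X_a)\bigr)_{1\le a,b\le k}\,.
\]
This is an invariant polynomial of degree~$jk$ on~$(\gl_r)^{2k}$.

\begin{lemma}\label{lem:D}
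If $k>r^2$, then $D_kP=0$. If $k\le r^2-1$ and $D_kP=0$, then $P$ is a multiple
of~$(\tr)^j$.
\end{lemma}

\begin{proof}
Let $W\subset\gl_r^*$ be the span of all the differentials~$dP_X$. Then
$D_kP=0$ if and only if~$\dim W<k$. This proves the first statement. The
space~$W$ is invariant under conjugation. If $\dim W<r^2-1$, it must therefore
lie in the line spanned by the trace, and $P$ is then a function of the trace.
\end{proof}

\begin{proposition}\label{prop:D}
Let $E$ and $E'$ be bundles of ranks $r$ and~$r'$ on~$X$. Let $P$ and~$P'$ be
homogeneous invariant polynomials of degree~$j$ on $\gl_r$ and~$\gl_{r'}$. If
$P[E]=P'[E']$, then $(D_kP)[E]=(D_kP')[E']$ in~$R_{2k}(X)$.
\end{proposition}

\begin{proof}
For $s\in\bbC^{2k}$, the map $\alpha\mapsto(s_1\alpha,\dots,s_{2k}\alpha)$
from $\Omega$ to~$\Omega^{\oplus2k}$ induces a ring homomorphism
$z\mapsto z(s)$ from $R_1(X)$ to~$R_{2k}(X)$. It depends polynomially on~$s$.
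If $z=P[E]$, then $z(s)$ is represented by $P\bigl(\sum s_i\Theta_{E,i}\bigr)$.
Hence, with $e_1,\dots,e_{2k}$ the standard basis,
\[
(D_kP)[E]=\det\Bigl(\frac{\partial z}{\partial s_a}(e_{k+b})\Bigr)_{1\le a,b\le k}\,.
\]
The right hand side depends only on~$z$.
\end{proof}

\subsection{The Grassmannian}\label{ssec:Gr}
At a point of~$\Gr(m,n)$, choose unitary frames of $S$ and~$Q$. A tangent
vector is then an $l$-by-$m$ matrix. Let $\omega$ be the $l$-by-$m$ matrix of
coordinate $(1,0)$-forms. The structure equations give
\begin{equation}\label{eq:curv}
\Theta_S=\xi\wedge\omega,
\end{equation}
where $\xi$ is a nonzero constant multiple of the conjugate transpose
of~$\omega$. The entries of~$\xi$ are a basis of the $(0,1)$-forms. The
curvature of~$\mathbb S_\lambda S$ is~$\rho_\lambda(\Theta_S)$.

The Chern classes of~$S$ generate the cohomology ring. Thus every class is of
the form~$P[S]$ for an invariant polynomial~$P$ on~$\gl_m$. Likewise, every
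rational class is a rational combination of the
classes~$\ch(\mathbb S_\lambda S)$.

\begin{proposition}\label{prop:harmonic}
An $\SU(n)$-invariant $(0,q)$-form on~$\Gr(m,n)$, with values in a tensor
bundle built from~$\Omega$, is $\dbar$-exact only if it is zero.
\end{proposition}

\begin{proof}
Invariant tensors on a symmetric space are parallel. The Chern connection of
the tensor bundle is induced by the Levi-Civita connection, so the form is
annihilated by~$\dbar^*$. It is thus orthogonal to all exact forms.
\end{proof}

\begin{proposition}\label{prop:stable}
If $f\ne0$ is a homogeneous invariant polynomial of degree~$d\le l$
on~$(\gl_m)^k$, then $f[S]\ne0$ in~$R_k\bigl(\Gr(m,n)\bigr)$.
\end{proposition}

\begin{proof}
Write $\Theta=(\Theta_{S,1},\dots,\Theta_{S,k})$. By
Proposition~\ref{prop:harmonic}, it suffices to show that the form~$f(\Theta)$
is nonzero. By~\eqref{eq:curv}, $\Theta=\Theta^1+\dots+\Theta^l$, where the
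entries of~$\Theta^a$ are the $2$-forms $\xi_{pa}\wedge\omega^{(i)}_{aq}$ and
$\omega^{(i)}$ is the $i$-th copy of~$\omega$. For fixed~$a$, these entries are
linearly independent. Different values of~$a$ involve disjoint sets of
generators of the exterior algebra.

Let $\tilde f$ be the symmetric $d$-linear form of~$f$. The part of~$f(\Theta)$
that has degree~$2$ in each of the first $d$ sets of generators
is~$d!\,\tilde f(\Theta^1,\dots,\Theta^d)$. The products of one entry from each
of $\Theta^1,\dots,\Theta^d$ are linearly independent, so this part is nonzero.
\end{proof}

\section{Cycles of Codimension Two}

\subsection{A cubic identity}
The obstruction in dimension~$6$ comes from the following property of the
symmetric group~$\mathfrak S_6$.

\begin{lemma}\label{lem:S6}
Let $\rho$ be the irreducible representation of~$\mathfrak S_6$ with
partition~$(2,2,2)$. As $\pi$ ranges over the fifteen products of three
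disjoint transpositions, the operators~$\rho(\pi)$ are linearly independent.
\end{lemma}

\begin{proof}
The representation~$\rho$ has dimension~$5$, and $\tr\rho(\pi)=3$ by the
Murnaghan--Nakayama rule. An outer automorphism of~$\mathfrak S_6$ carries the
transpositions to the elements~$\pi$. Composing with it turns~$\rho$ into an
irreducible representation of dimension~$5$ in which transpositions have
trace~$3$. The only such representation is the standard one on
$V=\{x\in\bbC^6\mid\sum x_i=0\}$.

There, the transposition~$(ij)$ acts as $1-p_{ij}$, with
$p_{ij}(x)=(x_i-x_j)(e_i-e_j)$. The $p_{ij}$ with $i<j$ are independent
on~$\bbC^6$, as their off-diagonal entries show. They all
annihilate~$(1,\dots,1)$, so they are independent on~$V$. Their sum acts on~$V$
as multiplication by~$6$. Suppose that $\sum b_{ij}(1-p_{ij})=0$, and set
$b=\sum b_{ij}$. Then every $b_{ij}$ equals~$b/6$. Summing gives $b=15b/6$, so
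all the~$b_{ij}$ vanish.
\end{proof}

\begin{proposition}\label{prop:cubic}
Let $u$ and~$v$ be holomorphic vector fields on a projective manifold~$X$. Let
$Z\subset X$ be a closed subscheme that is a local complete intersection of
pure codimension~$2$. Let $\theta\in H^2(X,\cO)$ be the contraction
of~$[Z]\in H^2(X,\Omega^2)$ with $u$ and~$v$. Then $\theta^3=0$
in~$H^6(X,\cO)$.
\end{proposition}

\begin{proof}
Let $F$ be the ideal sheaf of~$Z$. For a coherent sheaf, the role of curvature
is played by the Atiyah class in~$\Ext^1(F,\Omega\ot F)$. There are trace maps
$\Ext^q(F,F)\to H^q(X,\cO)$, and the traces of the powers of the Atiyah class
give the Chern character, up to nonzero constants~\cite[\S10.1]{HL}. For a
vector field~$w$, let $a_w\in\Ext^1(F,F)$ be the contraction of the Atiyah
class with~$w$. Set $a=a_u$ and~$b=a_v$. Since $c_1(F)=0$ and $\ch_2(F)=-[Z]$,
and since $\tr(ab)=-\tr(ba)$,
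\begin{equation}\label{eq:low}
\tr a=\tr b=0,\qquad\tr(ab)=\kappa\,\theta
\end{equation}
for a constant~$\kappa\ne0$.

First, I claim that $a_w^2=0$ for every~$w$. Let $F_j$ be the sheaf
$F\ot_\bbC\bbC[t]/(t^{j+1})$, on which a function~$f$ acts as multiplication
by~$\sum_pt^pw^p(f)/p!$. Then $F_1$ is the extension of~$F$ by~$F$ obtained
from the sheaf of $1$-jets by contraction with~$w$, so its class is~$\pm a_w$.
The sheaf~$F_2$ is an extension of~$F$ by~$tF_2\simeq F_1$. Its class
in~$\Ext^1(F,F_1)$ maps to~$\pm a_w$ under the projection~$F_1\to F$. The long
exact sequence of this projection now gives~$a_w^2=0$. Taking $w$ to be $u$,
$v$, and~$u+v$ yields $a^2=b^2=ab+ba=0$. Consequently,
\begin{equation}\label{eq:high}
\text{every word of length at least $3$ in $a$ and $b$ is zero.}
\end{equation}

Next, represent~$F$ by a bounded complex of vector bundles. The
group~$\mathfrak S_6$ acts on its sixth tensor power~$F^{\ot6}$. Let
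$e\in\bbC[\mathfrak S_6]$ be the central idempotent of the
representation~$\rho$ of Lemma~\ref{lem:S6}. I claim that the direct
summand~$eF^{\ot6}$ is acyclic. This can be checked locally, and with any
locally free resolution. Locally, $F$ is either~$\cO$ or is resolved by a
Koszul complex~$\cO\to\cO^2$. The first case is clear. In the second, the
$j$-th term of the sixth power is the tensor product of~$\cO$ with
\[
\operatorname{Ind}_{\mathfrak S_{6-j}\times\mathfrak S_j}^{\mathfrak S_6}
\bigl((\bbC^2)^{\ot(6-j)}\ot\operatorname{sgn}\bigr).
\]
By Schur--Weyl duality and Pieri's rule, the diagram of any constituent is
obtained from one with at most two rows by adding at most one box to each row.
Its third row thus has length at most~$1$. So $\rho$ does not occur, and the
claim holds. Therefore the ideal~$e\,\bbC[\mathfrak S_6]$ acts as zero
on~$F^{\ot6}$ in the derived category.

For $\pi\in\mathfrak S_6$, set
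\[
T(\pi)=\tr\bigl(\pi\circ(a\ot b\ot a\ot b\ot a\ot b)\bigr)\in H^6(X,\cO).
\]
For each matrix entry~$\rho_{ij}$, the element
$\sum_\pi\rho_{ij}(\pi^{-1})\,\pi$ lies in~$e\,\bbC[\mathfrak S_6]$, by the
orthogonality relations. Hence
\begin{equation}\label{eq:T}
\sum_{\pi\in\mathfrak S_6}T(\pi)\ot\rho(\pi^{-1})=0.
\end{equation}
Up to sign, $T(\pi)$ is the product, over the cycles of~$\pi$, of the traces of
the words in $a$ and~$b$ that are read along those cycles. Indeed, when $a$
and~$b$ are represented by Dolbeault forms with values in the endomorphisms of
the complex, this is the usual pointwise formula for a supertrace on a tensor
power.

By \eqref{eq:low} and~\eqref{eq:high}, $T(\pi)$ vanishes unless all the cycles
of~$\pi$ have length~$2$. By~\eqref{eq:T} and Lemma~\ref{lem:S6}, it vanishes
in these fifteen cases too. Finally,
$T\bigl((12)(34)(56)\bigr)=\pm\kappa^3\theta^3$.
\end{proof}

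\subsection{A sixfold}
Let $A$ be an abelian surface, with holomorphic symplectic form~$\omega_A$. Let
$Y$ be the variety of subschemes of length~$3$ in~$A$ whose points sum to zero,
and let $\Xi\subset A\times Y$ be the universal subscheme. The
projection~$\Xi\to Y$ is finite and flat of degree~$3$, and it is generically
\'etale.

By Beauville~\cite[\S7]{Be}, $Y$ is a simply connected projective manifold of
dimension~$4$, and $H^0(Y,\Omega^2)$ is spanned by a symplectic
form~$\omega_Y$. Where $\Xi\to Y$ is \'etale, $\omega_Y$ is the sum of the
pullbacks of~$\omega_A$ by the three sheets.

\begin{theorem}\label{thm:six}
The class of~$\Xi$ in~$H^4(A\times Y,\bbQ)$ is not a rational linear
combination of classes of local complete intersections of codimension~$2$. In
particular, it is not rationally smoothable.

There is a projective manifold of dimension~$d$ with an algebraic class that is
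not rationally smoothable if and only if~$d\ge6$. The class can always be taken
of codimension~$2$.
\end{theorem}

\begin{proof}
For a cycle~$Z$ of codimension~$2$ in~$X=A\times Y$, set
\[
I(Z)=\int_Z\bar\omega_A\wedge\omega_Y^2\wedge\bar\omega_Y\,.
\]
This is a linear function of~$[Z]$. Summing over the sheets of~$\Xi$ gives
\[
I(\Xi)=\int_Y\omega_Y^2\wedge\bar\omega_Y^2\ne0.
\]
It remains to show that $I(Z)=0$ when $Z$ is a local complete intersection.

Let $u,v$ be a basis of the vector fields on~$A$, regarded as vector fields
on~$X$. Since $H^1(Y,\cO)=0$, the K\"unneth components of~$[Z]$ that have
holomorphic degree~$2$ along~$A$ add up to
\[
\omega_A\wedge(x\,\bar\omega_A+y\,\bar\omega_Y)
\]
for some $x,y\in\bbC$. The other components are annihilated by contraction with
$u$ and~$v$. So $\theta$ is a nonzero multiple
of~$x\,\bar\omega_A+y\,\bar\omega_Y$, and Proposition~\ref{prop:cubic} gives
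\[
3xy^2\,\bar\omega_A\wedge\bar\omega_Y^2=0\quad\text{in }H^6(X,\cO).
\]
Thus $x=0$ or~$y=0$.

The number~$I(Z)$ is a fixed multiple of~$y$, so it vanishes if~$y=0$. The
number~$x$ is a fixed nonzero multiple of the degree of~$Z$ over~$Y$. If $x=0$,
then, since $Z$ is effective, none of its components dominates~$Y$. The
holomorphic $4$-form~$\omega_Y^2$ then pulls back to zero on each component,
and again~$I(Z)=0$. This proves the first statement.

For $d>6$, use the cycle $\Xi\times\bbP^{d-6}$ in~$X\times\bbP^{d-6}$. A smooth
subvariety of codimension~$2$ meets a general copy of~$X$ transversely, so a
smoothing would restrict to a smoothing of~$\Xi$. For $d\le5$, Kleiman's
theorem covers all codimensions~$c\ge2$, and Bertini's theorem covers divisors.
\end{proof}

\subsection{Bundles of rank two on Grassmannians}
As explained in the introduction, the result of this subsection should be
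compared with~\cite{Ra2}.

\begin{lemma}\label{lem:odd}
If $a$ and~$b$ are $2$-by-$2$ matrices of $1$-forms, then
\[
\tr(a^2b^2)=\bigl(\tr(ab)-\tfrac12\tr a\,\tr b\bigr)^2.
\]
\end{lemma}

\begin{proof}
Neither side changes when $a$ and~$b$ are replaced by their traceless parts.
Let $a_i$ and~$b_i$ be the components of these parts along the three Pauli
matrices. Then $\tr(ab)=2\sum a_ib_i$ and
$\tr(a^2b^2)=-4\sum a_ia_jb_ib_j=4\bigl(\sum a_ib_i\bigr)^2$.
\end{proof}

\begin{proposition}\label{prop:rank2}
If $m,l\ge3$ and $E$ is a holomorphic bundle of rank~$2$ on~$\Gr(m,n)$, then
$c_2(E)$ is a multiple of~$h^2$.
\end{proposition}

\begin{proof}
Write $\ch(E)=\sum n_\lambda\ch(\mathbb S_\lambda S)$. By
Proposition~\ref{prop:ch}, $\tau_q(E)$ is cohomologous to the invariant form
$\hat\tau_q=\sum n_\lambda\tau_q(\mathbb S_\lambda S)$. Consider the
expression
\begin{equation}\label{eq:quartic}
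\hat\tau_4(u,u,v,v)
-\bigl(\hat\tau_2(u,v)-\tfrac12\hat\tau_1(u)\,\hat\tau_1(v)\bigr)^2.
\end{equation}
It defines an invariant $(0,4)$-form with values in
$\operatorname{Sym}^2\Omega\ot\operatorname{Sym}^2\Omega$. By
Lemma~\ref{lem:odd}, the same expression in the forms~$\tau_q(E)$ is zero. So
\eqref{eq:quartic} is exact, and it vanishes by
Proposition~\ref{prop:harmonic}.

There are constants $\alpha$ and~$\beta$ such that
\[
\sum n_\lambda\tr\bigl(\rho_\lambda(x)\rho_\lambda(y)\bigr)
=\alpha\tr x\,\tr y+\beta\tr(xy)
\]
for all $x,y\in\gl_m$. Then $\ch_2(E)=\frac12\alpha h^2+\beta\ch_2(S)$, so it
suffices to show that~$\beta=0$.

In terms of matrix units, take $u=e_{11}$ and $v=e_{22}+e_{33}$, and compute
modulo the $1$-form~$\xi_{11}$. By~\eqref{eq:curv}, $\Theta_S(u)=-\xi u$. Since
$\tr(\xi u)=\xi_{11}$, one has~$\hat\tau_1(u)\equiv0$. Since
$u\xi u=\xi_{11}u$, one has~$(\xi u)^2\equiv0$. The square of a matrix of
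$1$-forms is half of its bracket with itself, so
$\rho_\lambda(\xi u)^2=\rho_\lambda\bigl((\xi u)^2\bigr)\equiv0$. Thus
$\hat\tau_4(u,u,v,v)\equiv0$. Finally,
\[
\hat\tau_2(u,v)\equiv\beta\tr(\xi u\xi v)
=\beta\,(\xi_{21}\xi_{12}+\xi_{31}\xi_{13}).
\]
The vanishing of~\eqref{eq:quartic} now gives
$2\beta^2\,\xi_{21}\xi_{12}\xi_{31}\xi_{13}\equiv0$, so~$\beta=0$.
\end{proof}

\subsection{Subvarieties of $\Gr(3,6)$}\label{ssec:G36}
In codimension~$2$, the Grassmannian~$\Gr(3,6)$ lies just outside the range in
which~\S\ref{sssec:BL} determines~$H^2$. The next proposition supplies the
missing information.

\begin{proposition}\label{prop:Pic}
The Picard group of a smooth subvariety $Z\subset M=\Gr(3,6)$ of
codimension~$2$ is generated by~$\cO(1)$.
\end{proposition}

\begin{proof}
By~\S\ref{sssec:BL}, $Z$ is simply connected and restriction on integral~$H^2$
has torsion-free cokernel. It therefore suffices to show that $H^{1,1}(Z,\bbR)$
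has dimension~$1$.

Write $[Z]=a\sigma_2+b\sigma_{11}$, with $a,b\ge0$ and~$a+b>0$. The normal
bundle~$N$ is globally generated, and $c_2(N)=\iota^*[Z]$. For
$D\in H^{1,1}(Z,\bbR)$ and $\gamma\in H^6(M,\bbR)$, the self-intersection
formula gives
\begin{equation}\label{eq:self}
\int_M(\iota_*D)^2\,\gamma=\int_ZD^2\,c_2(N)\,\gamma.
\end{equation}

First, I claim that $\iota_*D=0$ implies~$D=0$. For
$\lambda=(3,2)$, $(3,1,1)$, or~$(2,2,1)$, set
$q_\lambda(D)=\int_ZD^2\sigma_\lambda$. Each of these partitions contains both
$(2)$ and~$(1,1)$, and so does its complement in the $3$-by-$3$ square. By
Pieri's formula, $q_\lambda(h)>0$, and $[Z]h^3$ is a combination of the three
classes~$\sigma_\lambda$ with positive coefficients.

Suppose that $\iota_*D=0$. Then $D$ is $q_\lambda$-orthogonal to~$h$, so
$q_\lambda(D)\le0$ by~\S\ref{sssec:HR}. By~\eqref{eq:self} with~$\gamma=h^3$, a
combination of the~$q_\lambda(D)$ with positive coefficients is zero. So all
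three vanish, and $\int_ZD^2h^5=0$. Since $\int_ZDh^6=0$ as well, the classical
Hodge index theorem gives~$D=0$.

Now write
\[
\iota_*D=x(D)\,\sigma_3+y(D)\,\sigma_{21}+z(D)\,\sigma_{111}\,.
\]
Take $\gamma$ in~\eqref{eq:self} to be $\sigma_3=c_3(Q)$ and then
$\sigma_{111}=c_3(S^*)$. Pieri's formula gives
\begin{align*}
x(D)^2+y(D)^2&=\int_ZD^2\,c_5(N\oplus Q),\\
y(D)^2+z(D)^2&=\int_ZD^2\,c_5(N\oplus S^*).
\end{align*}
By~\S\ref{sssec:HR}, each of these semidefinite forms has rank at most~$1$.
Since $y(h)=a+b\ne0$, the linear forms $x$ and~$z$ are multiples of~$y$. Thus
$\iota_*$ has rank~$1$ on~$H^{1,1}(Z,\bbR)$. As it is injective, the proof is
complete.
\end{proof}

\begin{theorem}\label{thm:two}
If $3\le m\le n-3$, the class of every smooth subvariety of codimension~$2$
in~$\Gr(m,n)$ is a multiple of~$h^2$. In particular, neither $\sigma_2$
nor~$\sigma_{11}=c_2(S)$ is rationally smoothable.
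\end{theorem}

\begin{proof}
On~$\Gr(3,6)$, every line bundle has vanishing~$H^2$. By
Proposition~\ref{prop:Pic} and~\S\ref{sssec:Serre}, the class is therefore
$c_2(E)$ for a bundle~$E$ of rank~$2$, and Proposition~\ref{prop:rank2}
applies.

In general, restriction to a standard $\Gr(3,6)\subset\Gr(m,n)$ is an
isomorphism on~$H^4$. A general translate of the subvariety is transverse to
this~$\Gr(3,6)$. Apply the first case to each component of the intersection.
The last statement follows because~$h^2=\sigma_2+\sigma_{11}$.
\end{proof}

\section{Cycles of Any Codimension in Grassmannians}

In this section, $M=\Gr(m,n)$, and $Z\subset M$ is a smooth subvariety of
codimension~$c$ with normal bundle~$N$. The case $Z=M$ is allowed.

\subsection{Restriction to a subvariety}
The next proposition says that, in low degrees, the curvature of~$S$ satisfies
no new identities on~$Z$. It takes the place of Serre's construction.

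\begin{proposition}\label{prop:restrict}
Let $f\ne0$ be a homogeneous invariant polynomial of degree~$d$ on~$(\gl_m)^k$.
If $l\ge c+(ck+1)d$, then $f[\iota^*S]\ne0$ in~$R_k(Z)$.
\end{proposition}

\begin{proof}
Suppose that $f[\iota^*S]=0$, and set~$\gamma=f[S]$. The kernel~$J$ of the
surjection $B_M|_Z\to B_Z$ is the ideal generated by~$(N^*)^{\oplus k}$. This
bundle has rank~$ck$, so~$J^{ck+1}=0$. The restriction
$\gamma|_Z\in H^d(Z,B_M|_Z)$ maps to zero in~$H^d(Z,B_Z)$, so it is represented
by a form with values in~$J$. Hence the class $\delta=\gamma^{ck+1}$ restricts
to zero in~$H^*(Z,B_M|_Z)$.

It follows that $[Z]\cup\delta=0$ in~$H^*(M,\Omega^c\ot B_M)$. Indeed, let
$\psi\in H^*(M,\Omega^{\dim Z}\ot B_M^*)$ have complementary degree. Then
\[
\int_M[Z]\cup\langle\delta,\psi\rangle=\int_Z\langle\delta,\psi\rangle=0,
\]
and Serre duality applies.

Write $[Z]=P[S]$, with $P\ne0$ of degree~$c$. Map $\Omega^c$ into~$B_M$ using
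the first copy of~$\Omega$, and multiply. The class $[Z]\cup\delta$ then goes
to~$g[S]$, where
\[
g=P(X_1)\,f(X_1,\dots,X_k)^{ck+1}.
\]
So $g[S]=0$. But $g$ is nonzero and has degree at most~$l$. This contradicts
Proposition~\ref{prop:stable}.
\end{proof}

\subsection{Codimension less than $m$}

\begin{proposition}\label{prop:smallrank}
Let $E$ be a holomorphic bundle on~$Z$ of rank~$r$, where $1\le r<m$. Set
$k=r^2+1$, and suppose that $l\ge c+(2ck+1)rk$. If $1\le j\le r$ and
$z\in H^{2j}(M,\bbQ)$ satisfies $\iota^*z=c_j(E)$, then $z$ is a multiple
of~$h^j$.
\end{proposition}

\begin{proof}
Write $z=P[S]$ and $c_j(E)=P'[E]$, with $P$ and~$P'$ of degree~$j$. Since
$k>r^2$, Lemma~\ref{lem:D} gives~$D_kP'=0$. By Proposition~\ref{prop:D},
$(D_kP)[\iota^*S]=0$ in~$R_{2k}(Z)$. The polynomial~$D_kP$ has degree
$jk\le rk$ in $2k$ matrices, so it is zero by Proposition~\ref{prop:restrict}.
Since $k\le m^2-1$, Lemma~\ref{lem:D} shows that $P$ is a multiple
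of~$(\tr)^j$.
\end{proof}

\begin{theorem}\label{thm:small}
Suppose that $2\le c<m\le n/2$ and $n\ge8c^6$. Then the class of every smooth
subvariety of codimension~$c$ in~$\Gr(m,n)$ is a multiple of~$h^c$. In
particular, no Schubert class of codimension~$c$ is rationally smoothable.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:smallrank} with $E=N$, $j=r=c$, and~$z=[Z]$. With
$K=c^3+c\le\frac54c^3$, the required inequality is $l\ge2K^2+K+c$. It holds
because~$l\ge4c^6$. The last statement follows because there are at least two
Schubert classes of codimension~$c$, and all of them occur in~$h^c$.
\end{proof}

\begin{example}[The condition $c<m$ is sharp]
Suppose that $2\le m\le c\le l$. A general section of
$S^*\oplus\cO(1)^{\oplus(c-m)}$ has a smooth zero locus of codimension~$c$,
whose class $c_m(S^*)\,h^{c-m}$ is nonzero. This class vanishes on the
linear~$\bbP^l$ of $m$-planes that contain a fixed $(m{-}1)$-plane. So it is
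not a multiple of~$h^c$.
\end{example}

\subsection{Bundles of small rank}
When $m\le c$, the homogeneous bundles give further smooth classes. To see that
they account for all of them, I first describe the possible Chern classes of a
bundle on~$Z$.

Let $\rho:\gl_m\to\gl_r$ be a representation of Lie algebras. It need not
integrate to~$\GL_m$, but $\det\bigl(1+\rho(X)\bigr)$ is still an invariant
polynomial on~$\gl_m$. Let $c(\rho)=\sum c_j(\rho)\in H^*(M,\bbC)$ be the
corresponding characteristic class of~$S$.

\begin{theorem}\label{thm:bundles}
For all $r\ge1$ and $c\ge0$, there is an integer~$n_0(r,c)$ with the following
property. Suppose that $n\ge n_0(r,c)$ and~$m\le n/2$. Let $E$ be a holomorphic
bundle of rank~$r$ on a smooth subvariety $Z\subset\Gr(m,n)$ of
codimension~$c$. Then $c(E)=\iota^*c(\rho)$ for some representation
$\rho:\gl_m\to\gl_r$.
\end{theorem}

\begin{proof}
Take $n>2r+2c$. By~\S\ref{sssec:BL}, all the Chern classes of~$E$ are then
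restrictions of classes on~$M$.

Suppose first that~$m>r$. Once $n$ is large in terms of $r$ and~$c$,
Proposition~\ref{prop:smallrank} gives $c_j(E)=\gamma_j\,\iota^*c_1(S)^j$ for
some numbers~$\gamma_j$. Choose $t_1,\dots,t_r\in\bbC$ whose elementary
symmetric functions are the~$\gamma_j$, and set
$\rho(X)=(\tr X)\operatorname{diag}(t_1,\dots,t_r)$.

There remain finitely many values of~$m$, so $m$ can be fixed. Set~$k=m^2$.
By~\S\ref{sssec:Procesi}, there is a $d\ge r^2+1$ such that the traces of the
words of length at most~$d$ generate the invariant polynomials on~$(\gl_r)^k$.
Let $W$ be the set of nonempty words of length at most~$d$, and consider
\[
\Phi:(\gl_r)^k\to\bbC^W,\qquad\Phi(A)=\bigl(\tr w(A)\bigr)_{w\in W}\,.
\]
This is the quotient map of invariant theory followed by a closed embedding, so
its image is closed. The image is defined by finitely many
polynomials~$G_1,\dots,G_s$, which can be taken homogeneous when each
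coordinate is weighted by the length of its word. These data depend only on $r$
and~$m$.

Write $\ch(E)=\sum n_\lambda\,\iota^*\ch(\mathbb S_\lambda S)$. Define a linear
function on the enveloping algebra of~$\gl_m$ by
$\chi=\sum n_\lambda\tr\rho_\lambda$. Note that~$\chi(1)=r$. For each word~$w$,
the function
\[
f_w(X_1,\dots,X_k)=\chi\bigl(w(X_1,\dots,X_k)\bigr)
\]
is an invariant polynomial on~$(\gl_m)^k$; the word is evaluated in the
enveloping algebra. By~\eqref{eq:words}, applied on~$Z$,
\[
f_w[\iota^*S]=(\tr w)[E]\quad\text{in }R_k(Z).
\]

Since $E$ has rank~$r$, the forms $\tr w(\Theta_{E,1},\dots,\Theta_{E,k})$
satisfy the equations $G_a=0$ pointwise. Hence the homogeneous invariant
polynomials $g_a=G_a\bigl((f_w)_{w\in W}\bigr)$ satisfy~$g_a[\iota^*S]=0$.
Their degrees depend only on $r$ and~$m$. By Proposition~\ref{prop:restrict},
they are all zero once $n$ is large in terms of $r$, $m$, and~$c$.

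Evaluate them at a basis $x=(x_1,\dots,x_k)$ of~$\gl_m$. The point
$\bigl(f_w(x)\bigr)_{w\in W}$ then lies in the image of~$\Phi$. Thus there are
$r$-by-$r$ matrices $A=(A_1,\dots,A_k)$ such that
\begin{equation}\label{eq:chi}
\tr w(A)=\chi\bigl(w(x)\bigr)
\end{equation}
for all words of length at most~$d$, including the empty word. Passing to the
direct sum of the composition factors of~$\bbC^r$ does not change these traces.
So I can assume that the unital algebra~$\mathcal A$ generated by the~$A_i$ is
semisimple. The trace form is then nondegenerate on~$\mathcal A$. Also,
$\mathcal A$ is spanned by the words of length less than~$r^2$, since its
dimension is at most~$r^2$.

Write $[x_i,x_j]=\sum_pb_{ij}^px_p$, and set
$C_{ij}=[A_i,A_j]-\sum_pb_{ij}^pA_p$. By~\eqref{eq:chi},
$\tr\bigl(C_{ij}\,w(A)\bigr)=0$ for every word~$w$ of length less than~$r^2$.
Hence~$C_{ij}=0$, and $x_i\mapsto A_i$ defines a representation~$\rho$.

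Finally, \eqref{eq:chi} gives $\tr\rho(X)^j=\chi(X^j)$ for all $X\in\gl_m$
and~$j\le r$. The characteristic class of~$\iota^*S$ defined by the right hand
side is~$j!\ch_j(E)$. Newton's identities now give~$c(E)=\iota^*c(\rho)$.
\end{proof}

\begin{remark}[Infinitely extendable bundles]
Sato~\cite{Sa} studied bundles that extend to all the members of an infinite
tower of Grassmannians. The case $c=0$ of Theorem~\ref{thm:bundles} can be
viewed as a numerical counterpart of such results. It assumes no extension, and
the bound on~$n$ depends only on the rank.
\end{remark}

\subsection{The rationally smoothable classes}

\begin{theorem}\label{thm:span}
For every $c\ge1$, there is an integer~$n_0(c)$ with the following property. If
$n\ge n_0(c)$ and $m\le n/2$, then the space of rationally smoothable classes
in~$H^{2c}\bigl(\Gr(m,n),\bbQ\bigr)$ is the span of the classes~$c_c(F)$, where
$F$ ranges over the bundles of rank~$c$ of the form
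\begin{equation}\label{eq:F}
F=\bigoplus_a\,\mathbb S_{\lambda_a}S\ot(\det S)^{t_a},
\qquad t_a\in\mathbb Z.
\end{equation}
\end{theorem}

\begin{proof}
It suffices to compare the complex spans. Fix partitions~$\lambda_a$ whose
representations have total dimension~$c$. For complex numbers $t=(t_a)$, set
\[
z(t)=c_c\Bigl(\bigoplus_a\,(\rho_{\lambda_a}+t_a\tr)\Bigr).
\]
This is a polynomial in~$t$, and it equals~$c_c(F)$ when $t$ is integral. Its
values on any Zariski dense set have the same span as all of its values.

When the~$t_a$ are sufficiently negative integers, $F$ is globally generated.
The zero locus of a general section is then smooth of codimension~$c$, or
empty, and has class~$z(t)$. These values of~$t$ are Zariski dense, so every
class~$c_c(F)$ is rationally smoothable.

Conversely, let $Z$ be smooth of codimension~$c$, with $n\ge n_0(c,c)$
and~$n>4c$. By Theorem~\ref{thm:bundles},
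$\iota^*[Z]=c_c(N)=\iota^*c_c(\rho)$ for a representation~$\rho$ of
dimension~$c$. By~\S\ref{sssec:BL}, $[Z]=c_c(\rho)$. Every composition factor
of~$\rho$ has the form $\rho_\lambda+t\tr$ with~$t\in\bbC$. So $[Z]$ is one of
the classes~$z(t)$, and it lies in the span of the~$c_c(F)$.
\end{proof}

\begin{example}[The case $c=m$]
A representation of~$\mathfrak{sl}_m$ of dimension~$m$ is trivial, standard, or
dual to the standard one. For large~$n$, the rationally smoothable classes of
codimension~$m$ on~$\Gr(m,n)$ are therefore spanned by the
classes~$c_j(S)\,h^{m-j}$. When $m\le3$, these span the whole cohomology group.
When $m=4$, they span a hyperplane that does not contain~$c_2(S)^2$.
\end{example}

\section{Other Hermitian Symmetric Spaces}

Following~\cite{Br}, let $L_n$ be the Grassmannian of Lagrangian $n$-planes
in~$\bbC^{2n}$. Let $N_n^+$ be one component of the space of isotropic
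$n$-planes for a nondegenerate quadratic form on~$\bbC^{2n}$. For large~$n$,
Bryant shows that no positive multiple of a Schubert class of codimension~$3$
on these spaces is represented by a smooth subvariety. The next theorem shows
that, for large~$n$, only one ray of the effective cone contains smooth
classes.

\begin{theorem}
Suppose that $c\ge2$ and $n\ge8c^6$, and let $M$ be $L_n$ or~$N_n^+$. Then the
class of every smooth subvariety of codimension~$c$ in~$M$ is a multiple of the
$c$-th power of the hyperplane class.
\end{theorem}

\begin{proof}
Let $U$ be the tautological bundle on~$M$. Its Chern classes generate the
rational cohomology. The trivial bundle is an extension of $U^*$ by~$U$, so the
classes~$\ch_j(U)$ with $j$ odd already generate.

Write $\bbC^{2n}=\bbC^n\oplus(\bbC^n)^*$, with its natural skew-symmetric or
symmetric form. Sending a subspace to its direct sum with its annihilator
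defines a map $f:\Gr(c{+}1,n)\to M$. In the symmetric case, take~$M$ to be the
component that contains the image; the two components are isomorphic. Then
$f^*U=S\oplus Q^*$, so $f^*\ch_j(U)=2\ch_j(S)$ for odd~$j$. There are no
relations of degree at most~$c$ among $\ch_1(S),\dots,\ch_c(S)$. Thus $f^*$ is
injective on~$H^{2c}(M,\bbQ)$.

A general translate of a smooth subvariety~$Z\subset M$ is transverse to~$f$.
By Theorem~\ref{thm:small}, $f^*[Z]$ is a multiple of~$h^c$. Hence $[Z]$ is a
multiple of~$c_1(U)^c$.
\end{proof}

\begin{remark}[What remains open]
I have not tried to optimize the bound~$8c^6$. Theorem~\ref{thm:two} suggests
that the conclusion of Theorem~\ref{thm:small} may hold whenever
$c<m\le n/2$. For $c\ge3$, I do not know the least dimension of a manifold
carrying an algebraic class of codimension~$c$ that is not rationally
smoothable. Finally, Theorem~\ref{thm:bundles} imposes no condition on bundles
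over projective space, so Hartshorne's conjecture itself is not decided by
these results.
\end{remark}

\end{document}
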